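\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\N}{\mathbb N}
\newcommand{\tZ}{\widetilde Z}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\prop}{\operatorname{P}}
\newcommand{\cyc}{\operatorname{cyc}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sgn}{\operatorname{sgn}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\epsilon}{\varepsilon}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Convention}[Theorem]{Convention}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
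\newtheorem{Example}[Theorem]{Example}

\begin{document}

\title[$k$-cylinder square-tiled surfaces in large genus]
{Contribution of $k$-cylinder square-tiled surfaces to
Masur--Veech volumes in large genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the number of maximal horizontal cylinders of a random
square-tiled surface in any non-hyperelliptic component of a stratum of
Abelian differentials of large dimension $d$ is asymptotically distributed
as the number of cycles of a uniform random permutation of $d$ elements.
This was conjectured by Delecroix, Goujard, Zograf and Zorich. We prove
mod-Poisson convergence in the whole complex plane with error $O(1/d)$.
We also prove that the relative contribution of $k$-cylinder surfaces to the
Masur--Veech volume is equivalent to the normalized Stirling number
$s(d,k)/d!$ for all $k=o(d^{1/3}\log d)$. This range is optimal, and we
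compute the limit of the ratio at its boundary.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

\noindent\textbf{Cylinders of a random square-tiled surface.}
The Masur--Veech volume of a stratum of Abelian differentials is the leading
coefficient in the count of its square-tiled surfaces. Sorting these surfaces
by the number of maximal horizontal cylinders defines a probability
distribution $\prop_1,\prop_2,\dots$ on each connected component.
Delecroix, Goujard, Zograf and Zorich~\cite{DGZZ1} computed the contribution of
one-cylinder surfaces. Using the volume asymptotics of Aggarwal~\cite{Ag},
they deduced that $\prop_1\sim1/d$, where $d$ is the dimension of the stratum.
By the work of Chen, M\"oller, Sauvaget and Zagier~\cite{CMSZ}, the same
holds for the non-hyperelliptic spin components.

In~\cite{DGZZ2} the authors of~\cite{DGZZ1} found the large genus distribution
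of the number of cylinders for principal strata of \emph{quadratic}
differentials. For Abelian strata they conjectured that it is approximated by
the distribution of the number of cycles of a uniform permutation of $d$
elements. Yakovlev~\cite{Ya} obtained an exact generating function for the
$k$-cylinder contributions to the minimal strata $\cH(2g-2)$. For general
strata we know of no earlier asymptotic result for any $k\ge2$.
\medskip

\noindent\textbf{Large genus asymptotics of all contributions.}
We prove the conjecture uniformly for all non-hyperelliptic components, both
as mod-Poisson convergence and as a local limit theorem. A typical surface has
about $\log d$ cylinders, but the approximation persists up to
$k\asymp d^{1/3}\log d$. There it fails by an explicit factor which depends
on the stratum only through the proportion of simple zeroes. The known volume
asymptotics are not used in the proof; they are recovered from it.
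\medskip

\noindent\textbf{Characters and mismatched cylinders.}
Characters of symmetric groups count disconnected surfaces as well as
connected ones, and the connected part appears only after large
cancellations. We avoid these by giving the two ends of each cylinder
slightly different lengths, in such a way that no disconnected surface can be
glued. The character sum is then dominated by a single Frobenius coordinate
and reduces to a Hankel integral. The mismatch creates some degenerate
diagrams, which we remove afterwards.

Several ingredients come from earlier work. The count by characters and
vertex operators goes back to Eskin and Okounkov~\cite{EO}. Engel's appendix
to~\cite{DGZZ1} treats $k=1$ by means of hook partitions and the
Kerov--Olshanski theorem; Section~\ref{s:characters} extends this
computation. The dominance of terms in which nearly all zeroes are grouped
together is also the mechanism of~\cite{Ag}. The function
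$(\pi u/\sin\pi u)^t$ appears in~\cite{Ya}. The comparison of counts on and
off a wall through degenerate ribbon graphs is in the spirit of~\cite{Ya}
and of the completed volumes of~\cite{DGY}. The use of spin characters for the
parity follows Eskin, Okounkov and Pandharipande~\cite{EOP}; the difference
between the two parities for $k=1$ was found by Delecroix~\cite{De}.
\medskip

\noindent\textbf{Structure of the paper.}
Section~\ref{s:results} states the results. Section~\ref{s:diagrams}
expresses the contributions through separatrix diagrams and introduces the
modified count. This count is evaluated in Section~\ref{s:characters} and
compared with the true one in Section~\ref{s:bridges}.
Section~\ref{s:spin} treats the spin parity, and Section~\ref{s:proofs}
completes the proofs.

\section{Main results}\label{s:results}

\subsection{Strata of Abelian differentials}
Let $\cH=\cH(m_1,\dots,m_r)$ be a stratum with labeled zeroes of orders
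$m_i\ge1$, of which $\mu_1$ are simple. Put
$$
\nu_i=m_i+1,\qquad n=\nu_1+\dots+\nu_r,\qquad d=n+1=\dim_{\mathbb C}\cH .
$$
For a union $\cL$ of components of $\cH$, let $\cL_k(N)$ be the set of
$k$-cylinder square-tiled surfaces in $\cL$ with at most $N$ squares.
As in~\cite{DGZZ1},
$$
c_k(\cL)=2d\lim_{N\to\infty}\frac{\#\cL_k(N)}{N^d},\qquad
\Vol\cL=\sum_kc_k(\cL),\qquad \prop_k(\cL)=\frac{c_k(\cL)}{\Vol\cL}.
$$
By~\cite{KZ}, in genus at least $4$ the number $\varkappa$ of
non-hyperelliptic components of $\cH$ is $2$ if all $m_i$ are even, and $1$
otherwise. In the first case the two components have opposite spin parities.

Let $q_d(k)=s(d,k)/d!$ be the probability that a uniform permutation of $d$
elements has $k$ cycles. Then
\begin{equation}\label{eq:stirling}
\sum_kq_d(k)t^k=\frac{\Gamma(d+t)}{\Gamma(t)\,d!},\qquad
q_d(k)=\frac{(\log d)^{k-1}}{d\,(k-1)!}
\left(\frac1{\Gamma\bigl(1+\frac{k-1}{\log d}\bigr)}+o(1)\right),
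\end{equation}
where the second formula holds uniformly for $k=O(\log d)$, see~\cite{Hw}.

\subsection{Asymptotics in large genera}
In the following statements $d\to\infty$, and all error terms are uniform over
all non-hyperelliptic components $\cL$ of all strata of dimension $d$.

\begin{Theorem}\label{th:modPoisson}
For every $R>0$ one has, uniformly for complex $|t|\le R$,
$$
\sum_kc_k(\cL)\,t^k=\frac4{\varkappa\,\nu_1\cdots\nu_r}\,
d^{\,t-1}\left(\frac1{\Gamma(t)}+O_R\Bigl(\frac1d\Bigr)\right),
$$
and consequently
$$
\sum_k\prop_k(\cL)\,t^k
=d^{\,t-1}\left(\frac1{\Gamma(t)}+O_R\Bigl(\frac1d\Bigr)\right).
$$
\end{Theorem}

\begin{Theorem}\label{th:local}
For every $A>0$ one has, uniformly for $1\le k\le A\,d^{1/3}\log d$,
\begin{align}
\frac{\prop_k(\cL)}{q_d(k)}
&=1+O_A\left(\frac1d+\frac{k^3}{d\log^3d}\right),\label{eq:local}\\
\frac{\prop_k(\cL)}{q_d(k)}
&=\exp\left(\frac{27\,\mu_1k^3}{4\,d^2\log^3d}\right)+o(1).\label{eq:crossover}
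\end{align}
\end{Theorem}

The case $k=1$ contains the asymptotics $d\cdot\prop_1\to1$ of~\cite{DGZZ1}.

\begin{Corollary}\label{cor:TV}
One has $\sum_k|\prop_k(\cL)-q_d(k)|=O(1/d)$.
\end{Corollary}

\begin{proof}
Sum~\eqref{eq:local} over $k\le d^{1/3}$, using
$\sum_kk^3q_d(k)=O(\log^3d)$. Both tails are $O(d\,2^{-d^{1/3}})$, by
Theorem~\ref{th:modPoisson} and~\eqref{eq:stirling} at $t=2$.
\end{proof}

\begin{Example}
In the principal stratum $\mu_1=(d-1)/2$. If $k\sim x\,d^{1/3}\log d$, then
$\prop_k/q_d(k)\to e^{27x^3/8}$. Thus the range $k=o(d^{1/3}\log d)$, in which
$\prop_k\sim q_d(k)$ for all components, cannot be enlarged.
\end{Example}

\begin{Remark}
Hyperelliptic components have to be excluded, since for them $\prop_1$ is
exponentially small~\cite{DGZZ1}. We do not determine the asymptotics of
$\prop_k$ when $k/(d^{1/3}\log d)\to\infty$.
\end{Remark}

\section{Separatrix diagrams}\label{s:diagrams}

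\begin{Convention}\label{conv}
Throughout, $n$ is large and $\psi\in S_n$ is an even permutation with $r$
cycles, of lengths $\nu_i$. We allow $\psi$ to have fixed points, and denote
their number by $b$. We fix $A$ and a parameter $1\le\tau\le An^{1/3}$, and put
$$
K=n^{0.97}/\tau,\qquad M=n^{0.98}/\tau,\qquad w_0=e^{-\log^2n}.
$$
Note that $K\log^2n=o(M)$ and $M\ge n^{0.6}$. The letter $C$ denotes constants
which may change from line to line and depend only on $A$.
\end{Convention}

\subsection{Contribution of a single diagram}

\begin{Definition}
A \emph{partial diagram} $D$ for $\psi$ consists of a permutation $\sigma$ and
a matching of some cycles of $\sigma$ with cycles of $\sigma'=\psi\sigma$.
The matched pairs are its \emph{cylinders}, and $k(D)$ is their number. The
unmatched cycles are its \emph{legs}. A \emph{diagram} is a partial diagram
without legs.
\end{Definition}

The \emph{graph} of a diagram has the cylinders as vertices and
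$[n]=\{1,\dots,n\}$ as its set of edges. An edge $e$ is directed from the
vertex carrying the $\sigma$-cycle of $e$ to the vertex carrying its
$\sigma'$-cycle. For partial diagrams we add a vertex $*$ carrying all legs.

Given edge lengths $\ell_e$, the \emph{perimeter} $\ell(\gamma)$ of a cycle
$\gamma$ is the sum of the lengths of its edges. Let $\Delta(D)$ be the cone of
nonnegative $\ell$ for which the two cycles of each cylinder $v$ have the same
perimeter $w_v$, called the \emph{width}. This is the cone of nonnegative
circulations on the graph. If the graph is connected, the lengths of the edges
outside a spanning tree are integral coordinates on the space of circulations.
They define a measure $d\ell$.

The strongly connected components of the graph are called \emph{blocks}.
An edge between two blocks has length zero on $\Delta(D)$. Hence, for connected
$D$, the cone has positive measure exactly when every such edge is a
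\emph{bridge}, that is, when its removal disconnects the graph. We then call
$D$ \emph{tree-like}; its cone is the product of the cones of its blocks. Put
$$
\rho(w)=\frac w{e^w-1},\qquad
I(D)=\int_{\Delta(D)}\prod_v\rho(w_v)\,d\ell,\qquad
Z_\psi(t)=\sum_{D}I(D)\,t^{k(D)},
$$
where the sum is over strongly connected diagrams.

\begin{Lemma}\label{lm:volume}
If $\psi$ has cycle lengths $m_i+1$, then
$\displaystyle\sum_kc_k(\cH)t^k=\frac{2Z_\psi(t)}{n!\,\nu_1\cdots\nu_r}$.
\end{Lemma}

\begin{proof}
Mark an outgoing horizontal separatrix at each zero, in one of $\prod\nu_i$
ways. This labels the horizontal saddle connections so that the rotation by
$2\pi$ around the zeroes acts as $\psi$. Following their upper and lower sides
gives $\sigma$ and $\psi\sigma$. Thus a marked square-tiled surface is the same
as a connected diagram with a positive integer circulation, together with a
height and a twist for each cylinder. Positive circulations exist only on
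strongly connected diagrams. Surfaces with automorphisms are negligible.

Give a surface with $N$ squares the weight $e^{-\epsilon N}$. A cylinder of
width $w$ contributes $w\sum_{h\ge1}e^{-\epsilon hw}=\rho(\epsilon w)/\epsilon$,
and $\dim\Delta(D)=d-k$. So the surfaces with diagram $D$ have total weight
asymptotic to $\epsilon^{-d}I(D)$ as $\epsilon\to0$. By the definition of $c_k$,
the unmarked $k$-cylinder surfaces have total weight
$\frac12n!\,c_k\epsilon^{-d}+o(\epsilon^{-d})$.
\end{proof}

\subsection{Rooted diagrams}
Let $\rho^\bullet(w)=\rho(w)-w\rho'(w)=w^2e^w/(e^w-1)^2$. Let $\rho_0$ and
$\rho_1$ be the products of $\rho$ and $\rho^\bullet$ with the indicator
function of $[w_0,\infty)$. A tree-like diagram with a distinguished cylinder
$v$, the \emph{root}, is \emph{admissible} if all its bridges are directed away
from $v$. The modified count is
$$
\tZ_\psi(t)=\sum_{(D,v)\ \mathrm{admissible}}J(D,v)\,t^{k(D)},\qquad
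J(D,v)=\int_{\Delta(D)}\rho_1(w_v)\prod_{v'\ne v}\rho_0(w_{v'})\,d\ell .
$$
Because of the cutoff, a diagram contributes only if each block contains an
edge.

\begin{Lemma}\label{lm:weights}
A tree-like diagram with $n$ edges and $k$ cylinders satisfies
$\sum_vJ(D,v)\le d\,I(D)\le d\,(2n/k)^k$. A strongly connected diagram with
$n'\le n$ edges satisfies
\begin{align*}
\int\prod_v\rho_0(w_v)\,d\ell&=I(D)\bigl(1+O(n^2w_0)\bigr),\\
\sum_vJ(D,v)&=(n'+1)I(D)\bigl(1+O(n^2w_0)\bigr).
\end{align*}
\end{Lemma}

\begin{proof}
Replacing $\rho(w)$ by $\rho(sw)/s$ multiplies the integral of a diagram with
$n'$ edges by $s^{-n'-1}$. Differentiating at $s=1$ gives
$\sum_vJ(D,v)=(n'+1)I(D)$ in the absence of the cutoff.

Since $\rho(w)\le(1+w)e^{-w}$, the integrand of $I(D)$ is at most
$(1+W/k)^ke^{-W}$, where $W=\sum_e\ell_e$. This function is decreasing, so we may
replace $W$ by the sum of the $n-k+1$ coordinates. The $k$-th moment of a sum of
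$n-k+1$ independent standard exponential variables is at most $n^k$. Hence
$I(D)\le(1+n/k)^k$.

Finally, let $D$ be strongly connected, and choose a simple directed cycle
through a vertex $v$. Add $jw_0$ to the lengths of its edges, for integers
$0\le j\le1/(kw_0)$. The resulting translates of the set $\{w_v<w_0\}$ are
disjoint. The logarithmic derivatives of $\rho$ and $\rho^\bullet$ are at least
$-1$, so each translation decreases the integrand by at most a factor $e$. Thus
$\{w_v<w_0\}$ carries a fraction $O(kw_0)$ of each integral.
\end{proof}

\subsection{Counting bounds}

\begin{Lemma}\label{lm:entropy}
Consider objects of positive integer sizes with sum $n$, at most $b'$ of which
have size $1$. Let $x_1,\dots,x_J\ge0$ have sum at most $1$. For an assignment
of the objects to $J$ boxes, let $n_j$ be the total size in box $j$. The sum of
$\prod_jx_j^{n_j}$ over the assignments with $\max_jn_j\le n-M'$ is at most
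$J^{b'/2}e^{-M'/2}$.
\end{Lemma}

\begin{proof}
For such an assignment $\prod x_j^{n_j}\le\prod(n_j/n)^{n_j}\le e^{-M'}$, so
$\prod x_j^{n_j}\le e^{-M'/2}\prod x_j^{n_j/2}$. The sum of the last product over
all assignments is the product of $\sum_jx_j^{p/2}$ over the sizes $p$. Each
factor is at most $1$ if $p\ge2$, and at most $\sqrt J$ if $p=1$.
\end{proof}

\begin{Lemma}\label{lm:wishart}
If $\varphi\in S_m$ has cycle lengths $p_i$ and $T\ge1$, then
$$
\sum_{\sigma\in S_m}T^{\cyc\sigma+\cyc\varphi\sigma}\le
\prod_i\Bigl(C\,T^{\frac12+\frac1{2p_i}}+(m!)^{\frac1{2m}}\Bigr)^{2p_i},
$$
where $\cyc$ denotes the number of cycles.
\end{Lemma}

\begin{proof}
We may assume that $T$ is an integer. Let $X$ be a $T\times T$ matrix of
independent standard complex Gaussians. By Wick's formula the left-hand side is
$\mathbb E\prod_i\|X\|_{2p_i}^{2p_i}$, with Schatten norms. The function
$\|X\|_{2p}$ is $1$-Lipschitz, and its mean is at most
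$T^{1/2p}\,\mathbb E\|X\|_{\mathrm{op}}\le CT^{1/2+1/2p}$. By Gaussian
concentration it exceeds its mean by $y$ with probability at most $e^{-y^2}$.
So its $L^{2m}$-norm is at most the mean plus $(m!)^{1/2m}$. Apply H\"older's
inequality.
\end{proof}

\begin{Corollary}\label{cor:tail}
If $b$ is bounded and $k\ge n^{0.96}$, the coefficients of $t^k$ in $Z_\psi$ and
in $\tZ_\psi$ are at most $n!\,n^{-k/10}$.
\end{Corollary}

\begin{proof}
For $T=n^{0.6}$ the bound of Lemma~\ref{lm:wishart} is $n!\exp(O(n^{0.95}))$.
So at most $n!\,n^{-1.2k}\exp(O(n^{0.95}))$ permutations $\sigma$ have
$\cyc\sigma=\cyc\psi\sigma=k$. Multiply by $k!$ for the matching and by
$d\,(2n/k)^k$ for the weight.
\end{proof}

An \emph{arc} of $\psi$ is either a whole cycle or a proper part
$x,\psi x,\dots,\psi^{p-1}x$ of a cycle with $p\ge2$. A \emph{piece} of size $m$
is a family of disjoint arcs of total length $m$. Closing each arc into a cycle
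turns a piece into a permutation of $m$ letters. For $\vartheta\in\{1,\tau\}$ put
$$
E_m(\vartheta)=n^{-m}\sum_{\text{pieces of size }m}\ \sum_D
\vartheta^{\#\text{legs}}\,\tau^{k(D)},
$$
where $D$ runs over the partial diagrams for this permutation.

\begin{Lemma}\label{lm:pieces}
For $1\le m<M$,
\begin{equation}\label{eq:Em}
E_m(\vartheta)\le2^b\left(C\Bigl(\frac{\vartheta^3}{mn}+n^{-0.02}\Bigr)\right)^{m/2}.
\end{equation}
If $b=0$, then for every constant $C_0$,
\begin{equation}\label{eq:sumEm}
\sum_{1\le m<M}C_0^mE_m(\vartheta)=O\bigl((\vartheta^3+\tau^{3/2})/n\bigr).
\end{equation}
\end{Lemma}

\begin{proof}
Let $T=\vartheta+\sqrt{\tau m}$. If $\sigma$ and $\sigma'$ have $f$ and $f'$
cycles, the sum over matchings is
$$
\sum_j\binom fj\binom{f'}j\,j!\,\tau^j\vartheta^{f+f'-2j}\le T^{f+f'},
$$
because $j!\le m^j$. By Lemma~\ref{lm:wishart}, a piece with arcs of lengths $p_i$
contributes at most $C^m\prod y_{p_i}$ to $E_m$, where $y_p=(T^{p+1}+m^p)/n^p$.

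Put $\delta^2=(T^3/m+m)/n$. Both $T/(n\delta)$ and $m/(n\delta)$ are at most
$\sqrt{m/n}\le1/2$. There are at most $n$ arcs of each length, and
$\sum_{p\ge2}ny_p\delta^{-p}\le2ny_2\delta^{-2}=2m$. Therefore the sum of
$\prod y_{p_i}$ over the pieces of size $m'$ without fixed points is at most
$e^{2m}\delta^{m'}$. There are $2^b$ sets of fixed points, and
$y_1\le Cn^{-0.02}$. Hence $E_m\le2^b(C\max(\delta,n^{-0.02}))^m$, and
$E_m\le(C\delta)^m$ if $b=0$. Finally,
$$
\delta^2\le\frac Cn\Bigl(\frac{\vartheta^3}m+\tau^{3/2}m^{1/2}+m\Bigr)
\le C\min\Bigl(\frac{\vartheta^3}{mn}+n^{-0.02},\
\frac{(\vartheta^3+\tau^{3/2})m}n\Bigr).
$$
The first bound gives~\eqref{eq:Em}. If $b=0$, then $E_1=0$. For $m\ge2$ apply
the second bound to $\delta^2$ and the first to $\delta^{m-2}$. This
gives~\eqref{eq:sumEm}.
\end{proof}

\section{Counting rooted diagrams based on characters}\label{s:characters}

For $|t|\le\tau$ and a large absolute constant $C_1$, put
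$$
\cM(t)=\frac{\sqrt\tau\,e^\tau}d\Bigl(\frac d\tau\Bigr)^{\Re t}e^{C_1(\tau-\Re t)},
\qquad \cQ=\frac{(ed/\tau)^\tau}{d\sqrt{\log d}} .
$$
On the circle $t=\tau e^{i\theta}$ the function $\cM$ has a Gaussian peak of
width $(\tau\log d)^{-1/2}$ at $\theta=0$. Thus
\begin{equation}\label{eq:circle}
\int_{-\pi}^\pi\cM\,d\theta=O(\cQ),\qquad
\int_{-\pi}^\pi|\theta|\,\cM\,d\theta=o(\cQ).
\end{equation}

\begin{Proposition}\label{pr:main}
Let $b\le3K$. There is an entire function $\Phi$ such that
\begin{equation}\label{eq:coeff}
[t^k]\tZ_\psi=2\,d!\,\bigl([t^k]\Phi+O(e^{-M/3})\bigr)\qquad\text{for }k\le3K,
\end{equation}
and such that, for $|t|\le\tau$:
\begin{enumerate}
\item[(i)] $\Phi(t)=O(2^b\cM(t))$;
\item[(ii)] if $b=0$, then $\Phi(t)=d^{\,t-1}/\Gamma(t)+O(\tau^3\cM(t)/d)$;
\item[(iii)] if $b=0$ and $\tau\asymp n^{1/3}$, then
$\Phi(t)=e^{2\mu_1t^3/d^2}d^{\,t-1}/\Gamma(t)+o(\cM(t))$, where $\mu_1$ is the
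number of $2$-cycles of $\psi$.
\end{enumerate}
Moreover, $d^{\,t-1}/\Gamma(t)=O(\cM(t))$.
\end{Proposition}

Lemma~\ref{lm:weights} shows that $d\,Z_\psi\le2\tZ_\psi$ coefficientwise. So (i)
and Cauchy's formula give
\begin{equation}\label{eq:upper}
[t^k]Z_\psi\le C\,2^b\,n!\,\cQ\,\tau^{-k}\qquad\text{for }k,b\le3K .
\end{equation}
The rest of this section proves Proposition~\ref{pr:main}.

\subsection{A character formula}\label{ss:formula}
We work with symmetric functions, with power sums $p_w$, adjoint operators
$p_w^\perp=w\,\partial/\partial p_w$, and Schur functions $s_\lambda$. A
degree-preserving operator has a unique normal form
$$
\mathsf A=\sum_{k,k'}\frac1{k!\,k'!}\sum_{\alpha\in\N^k,\ \alpha'\in\N^{k'}}
\mathsf A^\sharp(\alpha';\alpha)\,p_{\alpha'}p_\alpha^\perp ,
$$
with $\mathsf A^\sharp$ symmetric in $\alpha$ and in $\alpha'$. Here
$\N=\{1,2,\dots\}$. Define
$$
F_\psi=\sum_{\sigma\in S_n}\sum_{\ell\in\N^n}\
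\prod_{\gamma'\text{ cycle of }\psi\sigma}p_{\ell(\gamma')}
\prod_{\gamma\text{ cycle of }\sigma}p^\perp_{\ell(\gamma)} .
$$

For an injection $\iota:[n]\to[N]$ let $z_\iota=\iota\psi\iota^{-1}\in S_N$.
The first return map of $h\in S_N$ to the image of $\iota$ is a permutation
$\sigma$, with return times $\ell$. Passing from $h$ to $z_\iota h$ replaces
cycles of lengths $\ell(\gamma)$ by cycles of lengths $\ell(\gamma')$. The
operators $p^\perp$ count the injections with given $(\sigma,\ell)$. So $F_\psi$
corresponds to multiplication by the central element $\sum_\iota z_\iota$, and
$$
F_\psi s_\lambda=\Sigma_\psi(\lambda)s_\lambda,\qquad
\Sigma_\psi(\lambda)=\sum_\iota\frac{\chi^\lambda(z_\iota)}{\dim\lambda}.
$$
Let $X(\lambda)$ be the set of signed Frobenius coordinates of $\lambda$: the
numbers $\lambda_i-i+\frac12$ and $-(\lambda'_i-i+\frac12)$, for $i$ up to the
rank of $\lambda$. Their absolute values add up to $|\lambda|$. The theorem of
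Kerov and Olshanski~\cite{KO} gives, for fixed $\psi$,
\begin{equation}\label{eq:KO}
\Sigma_\psi(\lambda)=\prod_{i=1}^r\ \sum_{x\in X(\lambda)}\sgn(x)\,x^{\nu_i}
+O(|\lambda|^{n-1}).
\end{equation}

We now introduce the mismatch $\xi=(1-k,1,\dots,1)\in\mathbb Z^k$. Its entries
add up to zero, but \emph{no nonempty proper subset of them does}. Put
$$
\cT_k^\epsilon(\mathsf A)=\frac{\epsilon^{n-k+1}}{(k-1)!}\sum_{\alpha\in\N^k}
\rho_1(\epsilon\alpha_1)\prod_{i=2}^k\rho_0(\epsilon\alpha_i)\,
\mathsf A^\sharp(\alpha+\xi;\alpha).
$$
All limits $\epsilon\to0$ are taken with $n$, $k$ and $w_0$ fixed.

\begin{Lemma}\label{lm:limit}
One has $\lim_{\epsilon\to0}\cT_k^\epsilon(F_\psi)=[t^k]\tZ_\psi$.
\end{Lemma}

\begin{proof}
The sum runs over diagrams rooted at the cylinder with index $1$, and over
positive integer lengths with net inflow $\xi_v$ at each vertex $v$. The factor
$1/(k-1)!$ cancels the numbering of the other cylinders. For a disconnected
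diagram there are no such lengths. For a connected one they lie within bounded
distance of $\Delta(D)$, so only tree-like diagrams contribute to the limit. The
net flow into a set of $j$ vertices not containing the root is $j$. So the
length forced on a bridge is positive exactly when the bridge is directed away
from the root. For an admissible diagram we get a Riemann sum for $J(D,v)$.
\end{proof}

The next lemma is the reason for introducing $\xi$.

\begin{Lemma}\label{lm:crude}
Let $k\le n$ and $\mathsf As_\lambda=a(\lambda)s_\lambda$. Suppose that
$|a(\lambda)|\le\eta|\lambda|^n+O(|\lambda|^{n-1})$ for all $\lambda$ of rank at
most $k$. Then
$\limsup_{\epsilon\to0}|\cT_k^\epsilon(\mathsf A)|\le\eta\,n!\,(n/w_0)^{Ck}$.
\end{Lemma}

\begin{proof}
Let $\alpha'=\alpha+\xi$. Express $\langle\mathsf Ap_\alpha,p_{\alpha'}\rangle$
through the normal form, and invert by inclusion--exclusion over the factors on
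which no $p^\perp$ acts. This gives
$$
\mathsf A^\sharp(\alpha';\alpha)\prod_i\alpha_i\alpha'_i
=\sum_\beta\ \prod_{i\text{ matched}}(-\alpha_i)\sum_\lambda
a(\lambda)\,\chi^\lambda(\alpha\setminus\beta)\,\chi^\lambda(\alpha'\setminus\beta),
$$
where $\beta$ runs over partial matchings of entries of $\alpha$ with equal
entries of $\alpha'$. Only partitions of rank at most $k$ occur.

We bound the number of terms with $|\alpha|\le N$ after expanding the characters
by the Murnaghan--Nakayama rule. Adding a border strip moves one particle of the
Maya diagram. Run the moves for $\alpha\setminus\beta$ forwards and those for
$\alpha'\setminus\beta$ backwards. View each factor $\alpha_i$ as the choice of
a position for a move and its reverse. We obtain $k$ moves to the right, of
lengths $\alpha_i$, and $k$ moves to the left, of lengths $\alpha'_i$, between
half-integers in $(-N,N)$. Each site is entered as often as it is left, so the
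moves form closed walks, say $j$ of them.

There are at most $(2k)!$ ways to organize the moves into walks, and $(2N)^j$
choices of starting sites. The conditions that the walks close up are flow
equations for $\alpha$ on a graph with $j$ vertices and $k$ edges: the edge $i$
joins the walks containing the two moves with index $i$. Summing the equations
over a component shows that the $\xi_i$ of its edges add up to zero. So the graph
is connected, and there are at most $N^{k-j+1}$ solutions $\alpha$. In total
there are at most $(Ck)^{3k}N^{k+1}$ terms.

Both $\rho_0(w)/w^2$ and $\rho_1(w)/w^2$ are at most $Cw_0^{-2}e^{-w}$. Group the
terms according to the integer $y=\lceil\epsilon|\alpha|\rceil$. The powers of
$\epsilon$ cancel, and we get the bound
$\eta\,(Ck/w_0)^{3k}\sum_{y\ge1}y^{n+k+1}e^{-y}+O(\epsilon)$.
\end{proof}

\subsection{The dominant Frobenius coordinate}
Let $k\le3K$ and let $\lambda$ have rank at most $k$. Expand the product
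in~\eqref{eq:KO} as a sum over assignments of the cycles of $\psi$ to elements of
$X(\lambda)$. By Lemma~\ref{lm:entropy}, the assignments in which every coordinate
receives total length at most $n-M$ contribute at most
$(2k)^{b/2}e^{-M/2}|\lambda|^n$. In any other assignment, a unique coordinate $x$
receives all cycles outside a $\psi$-invariant set $U$ of size $m<M$.

Recall the Bernstein operators~\cite[I.5, Example 29]{Ma}, defined by
$$
\sum_a\mathsf B_ax^a=\exp\Bigl(\sum_w\frac{x^wp_w}w\Bigr)
\exp\Bigl(-\sum_w\frac{x^{-w}p_w^\perp}w\Bigr).
$$
They satisfy $\mathsf B_as_\lambda=s_{(a,\lambda)}$, with the usual straightening
rule. So for $a\ge1$ one has $\mathsf B_a^\perp s_\lambda=0$ unless
$a-\frac12\in X(\lambda)$. In that case
$\mathsf B_a^\perp s_\lambda=\pm s_{\bar\lambda}$ and
$\mathsf B_a\mathsf B_a^\perp s_\lambda=s_\lambda$. Here $X(\bar\lambda)$ is
obtained by deleting $a-\frac12$ and shifting the other coordinates by one, apart
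from a possible coordinate $\pm\frac12$.

Apply~\eqref{eq:KO} to $\psi|_U$ and $\bar\lambda$. It shows that the assignments
with $x>0$ add up, within $O(|\lambda|^{n-1})$, to the eigenvalue of
$$
G=\sum_{U:\ m<M}\ \sum_{a\ge1}a^{n-m}\,\mathsf B_aF_{\psi|_U}\mathsf B_a^\perp .
$$
Since $\psi$ is even, the assignments with $x<0$ similarly give $\omega G\omega$,
where $\omega s_\lambda=s_{\lambda'}$. As $\omega p_w=(-1)^{w-1}p_w$, we have
$\cT_k^\epsilon(\omega G\omega)=\cT_k^\epsilon(G)$. Apply Lemma~\ref{lm:crude} to
$F_\psi-G-\omega G\omega$. By Lemma~\ref{lm:limit} and Convention~\ref{conv},
\begin{equation}\label{eq:G}
[t^k]\tZ_\psi=2\lim_{\epsilon\to0}\cT_k^\epsilon(G)+O(n!\,e^{-M/3}),
\end{equation}
provided that the limit exists. We now compute it.

\subsection{An integral formula}
Move all $p^\perp$ to the right in the generating series of
$\mathsf B_aF_{\psi|_U}\mathsf B_{a'}^\perp$, using $[p_w^\perp,p_w]=w$. By
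homogeneity, the normal form of $\mathsf B_aF_{\psi|_U}\mathsf B_a^\perp$ is the
coefficient of $z^{-a}$ in
\begin{equation}\label{eq:symbol}
\frac1{1-z}\exp\Bigl(\sum_w\frac{z^{-w/2}-z^{w/2}}w\,(p_w+p_w^\perp)\Bigr)\,
F_{\psi|_U}\bigl(p_w-z^{w/2},\,p_w^\perp-z^{w/2}\bigr).
\end{equation}
Here $p$ and $p^\perp$ are treated as commuting variables, and $|z|<1$. Set
$z=e^{-\epsilon u}$ and extract the coefficient by integrating over
$\Re u=\frac12$, $|\Im u|\le\pi/\epsilon$. The sum over $a$ produces the kernel
$$
\frac{\epsilon}{1-e^{-\epsilon u}}\sum_{a\ge1}a^{n-m}e^{-\epsilon ua}
\sim\frac{(n-m)!}{\epsilon^{n-m+1}u^{n-m+2}} .
$$
On the whole segment the left-hand side is bounded by a constant multiple of the
modulus of the right-hand side.

Put $f_u(w)=2\sinh(uw/2)/w$. The coefficient of $p_w$, and of $p_w^\perp$, in the
exponent is $\epsilon f_u(\epsilon w)$. In $\cT_k^\epsilon$ each index $i$ takes
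two variables, $p^\perp_{\alpha_i}$ and $p_{\alpha_i+\xi_i}$. There are three
cases.
\begin{itemize}
\item Both come from the exponential. The sum over $\alpha_i$ is asymptotic to
$\epsilon L_1(u)$ if $i=1$ and to $\epsilon L_0(u)$ otherwise, where
$L_j(u)=\int_0^\infty\rho_jf_u^2\,dw$.
\item Both come from $F_{\psi|_U}$. They form a cylinder of a partial diagram
for $\psi|_U$.
\item Exactly one comes from $F_{\psi|_U}$. It is a leg, with weight
$\epsilon\rho_1f_u$ or $\epsilon\rho_0f_u$.
\end{itemize}
The remaining cycles are legs with weight $-e^{-uw/2}$, where $w$ is the rescaled
perimeter.

Terms which take no variable from the exponential contain no negative power of
$z$. They integrate to zero both before and after the limit, so they may be kept
or dropped at will. In every other term the graph, including $*$, is connected,
by the property of $\xi$. As in Lemma~\ref{lm:limit}, it contributes to the limit
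only if it is tree-like with all bridges directed away from the \emph{source}.
The source is the cylinder with index $1$ if this is a cylinder of the partial
diagram, and is $*$ otherwise.

Let $\Xi_U(u,t)$ be the sum, over such partial diagrams with source $*$, of the
integrals over $\Delta(D)$ with weight $t\rho_0(w)$ for each cylinder and
$$
t\rho_0(w)f_u(w)-e^{-uw/2}
$$
for each leg. Let $\Xi_U^\bullet$ be the analogous sum in which exactly one
factor $\rho_0$ is replaced by $\rho_1$, with the corresponding source. In
particular, $\Xi_\emptyset=1$ and $\Xi_\emptyset^\bullet=0$.

A partial diagram with $j$ cylinders has $m-j$ free lengths. The other $k-j$
indices give a factor $\epsilon$ each, so all powers of $\epsilon$ cancel. Thanks
to the cutoff, the weights have exponentially decaying bounds independent of
$\Im u$. By dominated convergence,
\begin{equation}\label{eq:integral}
\lim_{\epsilon\to0}\cT_k^\epsilon(G)=\sum_U\frac{(n-m)!}{2\pi i}
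\int_{\Re u=\frac12}[t^k]\,e^{tL_0}\bigl(tL_1\Xi_U+\Xi_U^\bullet\bigr)
\frac{du}{u^{n-m+2}} .
\end{equation}

\subsection{Passing to a Hankel contour}
Without the cutoff, $L_0$ and $L_1$ would be $L$ and $uL'$, where
$$
L(u)=\int_0^\infty\frac{4\sinh^2(uw/2)}{w(e^w-1)}\,dw
=\sum_{j\ge1}\frac{\zeta(2j)}ju^{2j}=\log\frac{\pi u}{\sin\pi u}.
$$
The differences are entire functions, of size $O(w_0|u|^2)$ in the strip
$\frac12\le\Re u\le\frac32$. In this strip, for $|t|\le\tau$, each leg and each
cylinder has weight at most $C\tau|u|e^{-w/8}$. Hence $\Xi_U$ and $\Xi_U^\bullet$
are holomorphic there, and
\begin{equation}\label{eq:Xi}
|\Xi_U|+|\Xi_U^\bullet|\le(C|u|)^{2m}\sum_D\tau^{\#\text{legs}+k(D)} .
\end{equation}
Note also that $(n-m)!\le n!\,(2/n)^m$.

Move the contour in~\eqref{eq:integral} to the two half-lines $\Re u=\frac32$,
$\pm\Im u>0$, joined by a loop around the cut $[1,\frac32]$. On the half-lines
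$|L_0|+|L_1|\le C|u|^2$. By~\eqref{eq:Xi} and~\eqref{eq:Em} they contribute at
most $n!\,(2/3)^ne^{O(M)}$, which is negligible.

On the loop put $u=e^{-y/d}$. We may take the contour $\mathcal C$ in the
$y$-plane to consist of the circle $|y|=\tau$ and the two sides of
$[-d\log\frac32,-\tau]$. Then~\eqref{eq:coeff} follows from~\eqref{eq:G}, with
$$
\Phi(t)=\sum_U\frac{(n-m)!}{n!}\cdot\frac1{2\pi i\,d^2}\int_{\mathcal C}
e^yu^me^{tL_0}\bigl(tL_1\Xi_U+\Xi_U^\bullet\bigr)\,dy .
$$
For $y\in\mathcal C$ and $|t|\le\tau$ we have
$$
e^{tL_0}=(d/y)^te^{O(\tau|y|/d)},\qquad
tL_1=\frac{td}y\bigl(1+O(|y|/d)\bigr)=O(d).
$$
Let $\mathcal C_\infty$ be the contour $\mathcal C$ extended to $-\infty$. We
claim that
\begin{equation}\label{eq:hankel}
\frac1d\int_{\mathcal C_\infty}\bigl|e^y(d/y)^t\bigr|\,\frac{|y|}\tau\,
e^{C\tau|y|/d}\,|dy|=O(\cM(t)).
\end{equation}
Indeed, $(\Im t)^2/\tau\le2(\tau-\Re t)$. For $y=\tau e^{i\phi}$, the quantity
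$\tau^{\Re t}|e^yy^{-t}|$ equals
$$
\exp(\tau\cos\phi+\phi\Im t)\le
\exp\bigl(\tau-\tau\phi^2/10+3(\Im t)^2/\tau\bigr),
$$
and $\tau^2/d=O(1)$. This handles the circle. On the rays use
$\pi|\Im t|\le\tau+3(\Im t)^2/\tau$ and
$\int_\tau^\infty e^{-3x/4}(x/\tau)^{\tau+1}dx=O(\sqrt\tau)$.

By Hankel's formula,
$\frac1{2\pi i}\int_{\mathcal C_\infty}e^y\,t\,y^{-t-1}dy=1/\Gamma(t)$. Together
with~\eqref{eq:hankel}, this shows that $d^{\,t-1}/\Gamma(t)=O(\cM)$ and that the
term $U=\emptyset$ equals $d^{\,t-1}/\Gamma(t)+O(\tau^2\cM/d)$.
By~\eqref{eq:Xi} and~\eqref{eq:hankel}, the terms with $|U|=m\ge1$ add up to
$O(C^mE_m(\tau)\cM)$. Now (i) and (ii) follow from Lemma~\ref{lm:pieces}.

For (iii), the bound~\eqref{eq:Em} makes the sum over $m$ uniformly convergent, so
we may fix $m$. The terms with $\Xi_U^\bullet$ are $O(\cM/d)$.
By~\eqref{eq:hankel} we may restrict to $|y|\le\sqrt d$, where $u\to1$.

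Suppose that $U$ consists of $s$ cycles; there are at most $n^s$ such sets. The
triangle inequality for the transposition length gives
$\cyc\sigma+\cyc\sigma'\le m+s$. So these sets contribute
$O(n^{s-m}\tau^{m+s}\cM)=O(n^{(4s-2m)/3}\cM)$. Thus only $m=2s$ matters, and only
the coefficient of $t^{3s}$ in $\Xi_U$.

This coefficient comes from the partial diagrams with $3s$ legs. For these,
$\sigma$ is the product of one of the $2^s$ subsets of the transpositions of
$\psi|_U$. Each transposition gives three legs, of perimeters $\ell_1$, $\ell_2$
and $\ell_1+\ell_2$. Since $\rho(w)f_1(w)=e^{-w/2}$, its integral tends to
$\iint e^{-\ell_1-\ell_2}=1$. The terms with $m=2s$ therefore add up to
$$
\binom{\mu_1}s\Bigl(\frac{2t^3}{n^2}\Bigr)^s\frac{d^{\,t-1}}{\Gamma(t)}+o(\cM).
$$
Summing over $s$ proves (iii), and completes the proof of
Proposition~\ref{pr:main}.\qed

\section{Contribution of diagrams with bridges}\label{s:bridges}

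\subsection{Removing the bridges}
For $S\subset[n]$ let $\psi_S$ be the first return map of $\psi$ to $S$.

\begin{Lemma}\label{lm:bridges}
There are polynomials $\Pi_S$ and $Y$ with nonnegative coefficients such that, up
to a factor $1+O(n^2w_0)$ in each coefficient,
\begin{equation}\label{eq:bridges}
\tZ_\psi=d\sum_{S:\ n-|S|<M}Z_{\psi_S}\,\Pi_S+Y .
\end{equation}
They have the following properties.
\begin{enumerate}
\item $\Pi_{[n]}=1$, and $\sum_{|S|=n-m}n^{-m}\Pi_S(\tau)\le C^mE_m(1)$ for
$1\le m<M$.
\item If $[t^j]\Pi_S\ne0$, then $\psi_S$ has at most $b+\min(j,n-|S|)$ fixed
points.
\item $[t^k]Y\le n!\,e^{-M/3}$ for $k,b\le3K$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Consider a tree-like diagram in which each block contains an edge. Let $S$ be the
edge set of a block and let $e$ be a bridge adjacent to it. Let the \emph{branch}
$U$ consist of $e$ and all edges beyond $e$. Suppose that $e$ is directed away
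from $S$; the other case is symmetric.

The set $U$ is $\sigma'$-invariant, the set $U\setminus\{e\}$ is
$\sigma$-invariant, and $\sigma e\notin U$. Hence $\psi=\sigma'\sigma^{-1}$ leaves
$U$ only at $e$ and enters it only at $\sigma'e$, which differs from $e$. So $U$ is
a union of whole cycles of $\psi$ and of one arc from $\sigma'e$ to $e$.

Delete $e$ from its $\sigma$-cycle and make it a fixed point of $\sigma$. The
diagram splits into a diagram for $\psi_{[n]\setminus U}$ and a partial diagram for
the piece $U$, whose only leg is $\{e\}$. Conversely, any two such objects are
glued back in a unique way, by inserting $e$ into $\sigma$ just before the element
that precedes the arc in $\psi$.

Repeat this for all bridges adjacent to the block. We obtain a strongly connected
diagram $D_0$ for $\psi_S$, and a partial diagram for a piece supported on
$[n]\setminus S$. The set of possible pieces and partial diagrams does not depend
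on $D_0$. If $m=n-|S|<M$, then $S$ is the unique largest block.

The weight $J$ is a product over blocks. By Lemma~\ref{lm:weights}, up to a factor
$1+O(n^2w_0)$, the block $D_0$ contributes $(d-m)I(D_0)$ when the root runs over its
cylinders, and $I(D_0)$ when the root lies elsewhere. Collect everything else,
divided by $d$, into $\Pi_S$. The other blocks have weight at most $C^m$, which gives
(1). Each branch contains a cylinder and creates at most one new fixed point, which
gives (2).

Let $Y$ be the contribution of the diagrams all of whose blocks have at most $n-M$
edges. Color each edge by the block of its initial vertex. There are at most $k$
colors, with class sizes $n_j\le n-M+k$. The permutation $\sigma$ preserves the
colors, and $\psi$ changes them in at most $2k$ places. Choose these places and the
sizes $n_j$, in $n^{O(k)}$ ways. Cutting the cycles of $\psi$ at these places gives
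monochromatic segments, at most $b+2k$ of which have length $1$. For each coloring
of the segments, the number of $\sigma$ is at most
$$
\prod n_j!\le n!\,(n+1)^k\prod(n_j/n)^{n_j}.
$$
Sum over colorings by Lemma~\ref{lm:entropy}, with $x_j=n_j/n$. The matchings and
weights give another factor $n^{O(k)}$. The total is
$n!\,n^{O(k+b)}e^{-M/2}$, which proves (3).
\end{proof}

\subsection{Asymptotics of the true count}

\begin{Proposition}\label{pr:coefficients}
If $b=0$ and $k\le K$, then
$$
[t^k]Z_\psi=\frac1d\,[t^k]\tZ_\psi
+O\Bigl(\frac{\tau^{3/2}}n\,n!\,\cQ\,\tau^{-k}\Bigr).
$$
\end{Proposition}

\begin{proof}
Apply~\eqref{eq:upper} to $\psi_S$, with the same $\tau$. This is allowed by (2),
and decreasing $d$ to $d-m$ increases $\cQ$ by at most a constant factor. By (1),
\begin{equation}\label{eq:fixedm}
[t^k]\sum_{|S|=n-m}Z_{\psi_S}\Pi_S\le 2^bC^mE_m(1)\,n!\,\cQ\,\tau^{-k}
\qquad(k,b\le K,\ 1\le m<M).
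\end{equation}
Now use~\eqref{eq:bridges}, \eqref{eq:sumEm} and (3).
\end{proof}

For complex $t$ we have to preserve the cancellations between different $k$.

\begin{Proposition}\label{pr:complex}
If $b=0$ and $|t|\le R$, then
$Z_\psi(t)=2\,n!\,d^{\,t-1}\bigl(1/\Gamma(t)+O_R(1/d)\bigr)$.
\end{Proposition}

\begin{proof}
Assume $R\ge1$ and take $\tau=2R$, so that $\cM(t)\asymp d^{\Re t-1}$. We allow any
bounded $b$; the constants may depend on $R$ and $b$. The terms of degree greater
than $K$ are smaller than $n!$ times any power of $n$, both in $\tZ_\psi$ and in
$n!\,\Phi$. This follows from Corollary~\ref{cor:tail} and from Cauchy's estimate on
$|t|=2R$. So Proposition~\ref{pr:main} gives
\begin{equation}\label{eq:tZ}
\frac{\tZ_\psi(t)}d=
\begin{cases}
O(n!\,n^{\Re t-1})&\text{for bounded }b,\\
2\,n!\,d^{\,t-1}\bigl(1/\Gamma(t)+O(1/d)\bigr)&\text{for }b=0 .
\end{cases}
\end{equation}
In particular, $|Z_\psi(t)|\le Z_\psi(R)=O(n!\,n^{R})$.

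By~\eqref{eq:Em}, $E_m(1)\le2^b(Cn^{-0.01})^m$. Hence there is $m_0=m_0(R)$ such that
\begin{equation}\label{eq:recursion}
Z_\psi(t)=\frac{\tZ_\psi(t)}d-\sum_{1\le n-|S|\le m_0}Z_{\psi_S}(t)\,\Pi_S(t)
+O(n!\,n^{-R-2}).
\end{equation}
Indeed, the omitted terms of~\eqref{eq:bridges} have nonnegative coefficients and can
be estimated at $t=R$. Use Corollary~\ref{cor:tail} in degrees greater than $K$, and
\eqref{eq:fixedm} and (3) in the other degrees. The factors $1+O(n^2w_0)$ cause an
error of order $n^2w_0\tZ_\psi(R)$.

Suppose that $Z_\psi(t)=O(n!\,n^{\Re t-1+\theta})$ for every bounded $b$. This holds
for $\theta=2R+1$. Each $\psi_S$ in~\eqref{eq:recursion} has at most $b+m_0$ fixed
points. So (1) and~\eqref{eq:tZ} give the same statement with
$\max(0,\theta-0.01)$ in place of $\theta$. After finitely many steps we reach
$\theta=0$. For $b=0$, the sum in~\eqref{eq:recursion} is then
$O(n!\,n^{\Re t-2})$ by~\eqref{eq:sumEm}.
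\end{proof}

\section{Spin parity}\label{s:spin}

Assume now that all $\nu_i$ are odd. A diagram defines a closed surface: thicken the
ribbon graph and glue in an annulus for each cylinder. The surface carries an oriented
horizontal foliation whose singularities have even index. So it has a spin structure.
Its parity is the Arf invariant of the quadratic form given by the winding number plus
one~\cite{Jo,KZ}. For a flat surface this is the parity of its component. Let
$Z^\pm_\psi$, $\tZ^\pm_\psi$ and $F^\pm(\alpha';\alpha)$ be the sums $Z_\psi$,
$\tZ_\psi$ and $F_\psi^\sharp(\alpha';\alpha)$ with each diagram weighted by
$(-1)^{\text{parity}}$. In the last sum, cycles with equal indices are matched.

\subsection{Vanishing of the signed count}
Let $\widetilde S_N$ be a Schur double cover of $S_N$, with central element $-1$. A
tilde denotes a lift; for elements of odd order we take the unique lift of odd order.
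We use three classical facts.
\smallskip

\noindent\textbf{Cutting and pasting.} The parity is an invariant of spin
bordism~\cite{At}. Consequently, if two spin surfaces with the same boundary are closed
up by the same cap, the difference of the parities does not depend on the cap.
\smallskip

\noindent\textbf{Serre's formula}~\cite[Th\'eor\`eme 3]{Se}. Consider a degree $N$ cover
of a flat torus with monodromy $vhv^{-1}=z_1z_2h$, where the branch monodromies $z_1$,
$z_2$ have odd order. Its parity satisfies
$$
(-1)^{\text{parity}}=\pm\,\eta(v,h)\,\tilde v\tilde h\tilde v^{-1}
(\tilde z_1\tilde z_2\tilde h)^{-1}.
$$
Here $\eta(v,h)=-1$ if $v$ and $h$ are both even, and $\eta(v,h)=1$ otherwise. The
global sign depends only on $N$ and the cycle types of $z_1$, $z_2$. The cover need not
be connected, since the formula is compatible with disjoint unions.
\smallskip

\noindent\textbf{Schur's theorem}~\cite[Chapter 8]{HH}, \cite{St}. Each irreducible spin
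representation $V$ of $\widetilde S_N$ is labeled by a strict partition $\lambda$. For
odd $h$ put $\delta_V(\tilde h)=\tr_V\tilde h$. For even $h$ put
$\delta_V(\tilde h)=\tr_V(\mathsf J\tilde h)$ if there is an involution $\mathsf J$
intertwining $V$ with $V\otimes\sgn$, and $\delta_V(\tilde h)=0$ otherwise. Then
$\delta_V(\tilde h)=0$ unless $h$ has cycle type $\lambda$. For an $N$-cycle,
$\sum_V|\delta_V(\tilde h)|^2=N$. For $\lambda=(N)$, the normalized character of an
element $z$ of odd order is $\pm2^{-(N-\cyc z)/2}$.

\begin{Lemma}\label{lm:diagonal}
For $\alpha,\alpha'\in\N^k$, one has $F^\pm(\alpha';\alpha)=0$ unless $\alpha'$ is a
permutation of $\alpha$. For $k=1$, one has $|F^\pm(N;N)|\le2^{-(n-r)/2}N^{n-1}$.
\end{Lemma}

\begin{proof}
Fix $h,h'\in S_N$ with numbered cycles of lengths $\alpha$ and $\alpha'$. A pair
$(\iota,v)$ with $vh'v^{-1}=z_\iota h$ defines a cover of a flat annulus with one branch
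point, together with an identification of its boundary. Close it up by $k$ annuli
joining the circles with equal indices. Let $\Omega$ be the signed count of these pairs.
We may assume that some pair $(\iota_0,v_0)$ exists.

Use instead the mirror image of the cover $(\iota_0,v_0)$ as the cap. This changes
$\Omega$ only by a global sign. Put $h_1=z_{\iota_0}h$ and $x=vv_0^{-1}$. We obtain
covers of the torus with monodromy $xh_1x^{-1}=z_\iota z_{\iota_0}^{-1}h_1$. By Serre's
formula, $\pm\Omega$ is the coefficient of the identity in the element
$$
\Bigl(\sum_{x\in S_N}\eta(x,h_1)\,\tilde x\tilde h_1\tilde x^{-1}\Bigr)\,
\tilde h^{-1}\,\Bigl(\sum_\iota\tilde z_\iota^{-1}\Bigr)
$$
of the twisted group algebra. The last factor is central, and acts on $V$ by a scalar
$\theta_V$. By Schur's lemma, the first factor acts by
$\frac{N!}{\dim V}\delta_V(\tilde h_1)$ if $h_1$ is odd, and by
$-\frac{N!}{\dim V}\delta_V(\tilde h_1)\mathsf J$ if $h_1$ is even. Therefore
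$$
\Omega=\pm\sum_V\delta_V(\tilde h_1)\,\delta_V(\tilde h^{-1})\,\theta_V .
$$
This vanishes if the cycle types of $h$ and $h_1$ differ, and $h_1$ is conjugate to
$h'$. For $k=1$ its absolute value is at most $N^{n+1}2^{-(n-r)/2}$.

On the other hand, sort the pairs $(\iota,v)$ by the unramified components of the cover.
Pairs with no such component contribute $F^\pm(\alpha';\alpha)\prod\alpha_i\alpha'_i$.
The other pairs contribute multiples of values of $F^\pm$ at tuples obtained by
deleting equal entries from $\alpha$ and $\alpha'$ and reordering. Induction on $k$
finishes the proof.
\end{proof}

\begin{Proposition}\label{pr:spin}
For $k,b\le3K$ one has $[t^k]\tZ^\pm_\psi=O(n!\,e^{-n/5})$.
\end{Proposition}

\begin{proof}
Lemma~\ref{lm:limit} holds with signs. Also $n-r\ge\frac23(n-b)$. For $k=1$,
Lemma~\ref{lm:diagonal} gives the bound
$2^{-(n-r)/2}\int\rho^\bullet(w)w^{n-1}dw\le2^{1-(n-r)/2}d!$.

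Let $k\ge2$. Only those $\alpha$ for which $\alpha+\xi$ is a permutation of $\alpha$
contribute. By the property of $\xi$, this permutation is a $k$-cycle, so
$|\alpha_i-\alpha_j|<k$ for all $i,j$. We now drop the signs. In the limit, this
restriction leaves only the diagrams whose widths are all equal on $\Delta(D)$.

In such a diagram every simple directed cycle visits all vertices. So the graph is a
$k$-cycle with multiple edges. Each class of parallel edges is a cycle of both $\sigma$
and $\sigma'$, and hence a union of cycles of $\psi$. There are at most $k^r$ choices of
the ordered classes. If their sizes are $n_j$, there are at most $\prod(n_j-1)!$ choices
of $\sigma$, and
$$
I(D)=\int_0^\infty\rho(w)^k\prod_j\frac{w^{n_j-1}}{(n_j-1)!}\,dw .
$$
The total is at most
$d\,k^r\int(1+w)^kw^{n-k}e^{-kw}dw\le d!\,(2k)^{k+1}k^{r-n}$.
\end{proof}

\subsection{The signed count without bridges}

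\begin{Corollary}\label{cor:spin}
Let $b=0$. For $k\le K$ one has
$[t^k]Z^\pm_\psi=O(\tau^{3/2}n^{-1}n!\,\cQ\,\tau^{-k})$. For $|t|\le R$ one has
$Z^\pm_\psi(t)=O_R(n!\,n^{\Re t-2})$.
\end{Corollary}

\begin{proof}
Removing a branch as in Lemma~\ref{lm:bridges} deletes some cycles of $\psi$ and
shortens exactly one. The resulting permutation is even, since it admits a diagram. So
all its cycles still have odd length.

On the surface, a bridge is a separating loop. Pinching it gives the wedge of the
surfaces of the two sides, and does not change the winding numbers of curves avoiding
it. The Arf invariant is therefore the sum of the Arf invariants of the blocks.

It follows that~\eqref{eq:bridges} holds for the signed sums, with $\Pi_S$, $Y$ and the
errors dominated coefficientwise by their unsigned versions. The first assertion follows
from Proposition~\ref{pr:spin} and the proof of Proposition~\ref{pr:coefficients}.

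For the second, Proposition~\ref{pr:spin} and Corollary~\ref{cor:tail} give
$\tZ^\pm_\psi(t)=O(n!\,n^{-R-2})$ for bounded $b$. The iteration
of~\eqref{eq:recursion} then continues down to $\theta=-1$.
\end{proof}

\section{Proofs of the main results}\label{s:proofs}

Let $\psi$ have cycle lengths $m_i+1$, so that $b=0$. By Lemma~\ref{lm:volume},
\begin{equation}\label{eq:component}
\sum_kc_k(\cL)t^k=\frac2{\varkappa\,n!\,\nu_1\cdots\nu_r}
\bigl(Z_\psi(t)\pm(\varkappa-1)Z_\psi^\pm(t)\bigr),
\end{equation}
up to the contribution of a hyperelliptic component. Such components occur only for
$r\le2$, and their volumes are $e^{-n\log n+O(n)}$ by~\cite{AEZ}. This is negligible in
all the estimates below.

\begin{proof}[Proof of Theorem~\ref{th:modPoisson}]
The first formula follows from~\eqref{eq:component}, Proposition~\ref{pr:complex} and
Corollary~\ref{cor:spin}. Dividing by its value at $t=1$ gives the second.
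\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:local}]
First let $k-1\le\log d$. Put $D(t)=\sum_j(\prop_j(\cL)-q_d(j))t^j$. By
Theorem~\ref{th:modPoisson} and~\eqref{eq:stirling}, $d^{-t}D(t)=O(d^{-2})$ on the unit
disc. Since $D(0)=0$, the Schwarz lemma gives $D(t)=O(|t|\,d^{\Re t-2})$. Apply Cauchy's
formula on the circle of radius $(k-1)/\log d$, or let $t\to0$ if $k=1$. We get
$$
|\prop_k(\cL)-q_d(k)|=O\Bigl(\frac{(\log d)^{k-1}}{d^2\,(k-1)!}\Bigr)
=O\Bigl(\frac{q_d(k)}d\Bigr).
$$

Now let $k-1>\log d$, and define $\tau\ge1$ by
$$
k=\sum_{j=0}^{d-1}\frac\tau{\tau+j}=\tau\log\Bigl(1+\frac d\tau\Bigr)+O(1).
$$
Then $\tau\asymp k/\log d$. After increasing $A$, Convention~\ref{conv} applies and
$k\le K$.

The distribution proportional to $q_d(j)\tau^j$ is that of a sum of independent Bernoulli
variables with parameters $\tau/(\tau+j)$, $0\le j<d$. It has mean $k$ and variance at
most $k$. An integer mean of such a sum is a mode~\cite{Da}. By Chebyshev's inequality
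the mass at $k$ is therefore at least $1/(C\sqrt k)$. Hence
\begin{equation}\label{eq:lower}
q_d(k)\,\tau^k\ge\frac{\Gamma(d+\tau)}{C\sqrt k\,\Gamma(\tau)\,d!}\ge\frac{\cQ}C .
\end{equation}

Combine~\eqref{eq:component}, Proposition~\ref{pr:coefficients},
Corollary~\ref{cor:spin} and~\eqref{eq:coeff}. Divide by the volume, which is given by
Theorem~\ref{th:modPoisson}. Using~\eqref{eq:lower}, we obtain
$$
\prop_k(\cL)=[t^k]\Phi+O\bigl(q_d(k)\,\tau^{3/2}/d\bigr).
$$
By~\eqref{eq:stirling}, on the circle $|t|=\tau$ we have
$$
\sum_jq_d(j)t^j=\frac{d^{\,t-1}}{\Gamma(t)}+O(\tau^2\cM(t)/d).
$$
So Proposition~\ref{pr:main}(ii), Cauchy's formula, \eqref{eq:circle}
and~\eqref{eq:lower} give $[t^k]\Phi=q_d(k)(1+O(\tau^3/d))$. This
proves~\eqref{eq:local}.

By~\eqref{eq:local}, it suffices to prove~\eqref{eq:crossover} when
$k\asymp d^{1/3}\log d$. Then $\tau\sim3k/(2\log d)$. For $t=\tau e^{i\theta}$ we have
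$e^{2\mu_1t^3/d^2}=e^{2\mu_1\tau^3/d^2}+O(|\theta|)$. Proposition~\ref{pr:main}(iii) and
both estimates in~\eqref{eq:circle} now give
$$
[t^k]\Phi=q_d(k)\bigl(e^{2\mu_1\tau^3/d^2}+o(1)\bigr),
$$
which implies~\eqref{eq:crossover}.
\end{proof}

\end{document}
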